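\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}
\title[Durfee inequality for complete intersections]{The Durfee inequality for complete intersections}
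\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an isolated complete intersection singularity of dimension $n\geq2$ and of arbitrary codimension, we show that the Milnor number and the geometric genus satisfy $\mu>2^np_g$. The constant is optimal. For surfaces this is the inequality $\mu>4p_g$ conjectured by Kerner and N\'emethi as a correction to Durfee's conjecture, and in higher dimensions it is the codimension-free form of their conjecture. In fixed codimension we obtain their conjectured constant up to an error of lower order. The proofs rest on a Teissier type inequality for polar multiplicities, which is obtained by adding auxiliary variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question in singularity theory is how far the topology of a germ controls its analytic invariants. For an isolated complete intersection singularity, the first invariants on the two sides are the Milnor number $\mu$, which is the middle Betti number of a smoothing, and the geometric genus $p_g$, which counts the top degree forms on the punctured germ that do not extend to a resolution (see \cite{Lo} for background).

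Throughout, $(X,0)\subset(\C^N,0)$ is an isolated complete intersection singularity of dimension $n\geq2$ and codimension $r=N-n\geq1$. We take the embedding to be minimal, so that the equations $f_1,\dots,f_r$ vanish to order at least two.

Durfee \cite{Du} conjectured in 1978 that $\mu\geq6p_g$ if $n=2$. Kerner and N\'emethi \cite{KN1} showed that this fails for $r\geq2$. They introduced the constants
\[
C_{n,r}=\frac{r(r+1)\cdots(r+n-1)}{\int_{[0,1]^r}(\alpha_1+\dots+\alpha_r)^n\,d\alpha},
\]
which they write with Stirling numbers, and proposed \emph{the corrected Durfee conjecture} \cite{KN1,KN2}:
\begin{itemize}
\item[(a)] if $n=2$, then $\mu>4p_g$ for every $r$;
\item[(b)] if $n\geq3$, or if $(n,r)=(2,1)$, then $\mu\geq C_{n,r}\,p_g$.
\end{itemize}
As $r$ grows, $C_{n,r}$ decreases from $(n+1)!$ to $2^n$. So the bound predicted independently of the codimension is $\mu>2^np_g$.

For $r\geq2$ the conjecture is known for homogeneous singularities \cite{KN2} and for Newton non-degenerate ones with large diagrams \cite{KN3}. For surfaces, related inequalities involving the topology of the link are proved in \cite{KoN} and \cite{En}. Our first main result requires no such hypothesis.

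\begin{thm}\label{thm:main}
Every isolated complete intersection singularity of dimension $n\geq2$ satisfies
\[
\mu>2^n\,p_g .
\]
In particular, part (a) of the corrected Durfee conjecture is true.
\end{thm}

The constant $2^n$ is optimal for every $n$ (Example \ref{ex}). To state the finer results we need the following invariants.

\begin{defn}
Let $\mu_j$ be the Milnor number of a general $j$-dimensional linear section $X_j$ of $X$. Thus $\mu_n=\mu$ and $\mu_0=\operatorname{mult}_0X-1$, and we put $\mu_{-1}=1$. All these numbers are positive. The \emph{polar multiplicities} and their normalizations are
\[
m_j=\mu_j+\mu_{j-1},\qquad \nu_j=m_j\Big/\binom{j+r-1}{j},\qquad 0\leq j\leq n .
\]
\end{defn}

\begin{thm}\label{thm:teissier}
We have $\nu_j^2\leq\nu_{j-1}\nu_{j+1}$ for $0<j<n$, and $\nu_0\leq\nu_1\leq\dots\leq\nu_n$.
\end{thm}

\begin{thm}\label{thm:estimate}
For all $n\geq2$ and $r\geq1$ we have $C_{n,r}\,p_g\leq\mu+\mu_{n-1}$.
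\end{thm}

These two theorems carry most of the paper, so we sketch the argument. The strategy resembles one in the work of Deng, Li, Liu, Wang and Zhou \cite{DLLWZ} on residual Monge-Amp\`ere masses, where it is called ``enlarging the dimension''. They add variables to reach an invariant that Teissier's inequality does not control, apply the inequality upstairs, read the result on generic slices, and pass to a limit to get the exact constant.

Here the obstacle is that, for $r\geq2$, the number $m_n$ is the multiplicity of a module and not of an ideal. We add $r$ variables and consider
\[
F(z,w)=w_1f_1(z)+\dots+w_rf_r(z).
\]
Products of the derivatives $\partial F/\partial z_i$ are polynomials in $w$, and their leading coefficients form ideals on $X$ indexed by exponents $\alpha\in\N^r$. By Teissier's inequality, the multiplicities of these ideals define in the limit a \emph{convex} function of $\alpha$. Generic slicing shows that its mean over the simplex is $\nu_n$. A Frobenius argument, which has no counterpart in \cite{DLLWZ}, bounds $n!\,p_g$ by its integral over the cube. Comparing the cube with the simplex produces exactly $C_{n,r}$.

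The term $\mu_{n-1}$ in Theorem \ref{thm:estimate} is of lower order.

\begin{cor}\label{cor:asymptotic}
Fix $n$ and $r$. Over all singularities of dimension $n$ and codimension $r$,
\[
\limsup_{\mu\to\infty}\frac{p_g}{\mu}=\frac1{C_{n,r}} .
\]
\end{cor}

\begin{rem}
We do not prove the exact inequality (b) in general. What we obtain is its codimension-free form and its asymptotic form.
\end{rem}

Theorems \ref{thm:teissier} and \ref{thm:estimate} imply Theorem \ref{thm:main} for $n\geq4$. In the two remaining dimensions we need sharper estimates.

\begin{thm}\label{thm:low}
If $n=2$, then $12p_g\leq\frac{3r+1}{r+1}m_2-2m_1+\mu_0$. If $n=3$, then $24p_g\leq\frac{3r}{r+2}m_3-m_2$.
\end{thm}

The paper is organized as follows. In \S\ref{sec:teissier} we construct the convex function and prove Theorem \ref{thm:teissier}. In \S\ref{sec:estimate} we prove Theorem \ref{thm:estimate}, Corollary \ref{cor:asymptotic} and the case $n\geq4$ of Theorem \ref{thm:main}, and show that the constants are optimal. Surfaces and threefolds are treated in \S\ref{sec:low}. In \S\ref{sec:relations} we compare our results with earlier ones.

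\section{A Teissier type inequality for polar multiplicities}\label{sec:teissier}

By finite determinacy we may assume that the $f_j$ are polynomials. Let $\cO$ be the algebraic local ring of $\C^N$ at $0$, and let $R=\cO/(f_1,\dots,f_r)$, with maximal ideal $\fm$. This is a normal Cohen--Macaulay domain. We write $\ell$ for length, $e(\fb)$ for the multiplicity of an $\fm$-primary ideal, and $e(\fb;\Gamma)$ for its multiplicity on a subvariety $\Gamma$.

Let $R[w]_k$ be the module of forms of degree $k$ in $w_1,\dots,w_r$. Let $M\subset R[w]_1$ be the submodule generated by the $\partial F/\partial z_i$, with powers $M^k\subset R[w]_k$. Let $J\subset R$ be the ideal of maximal minors of the Jacobian matrix. Both $M$ and $J$ have finite colength.

For $0\leq j<n$, the polar variety $\Gamma_j$ is the closure of the critical locus of a general linear map $X\setminus\{0\}\to\C^{n-j+1}$. It is reduced of codimension $j$. In particular $\Gamma_0=X$, and $\Gamma_1$ is the divisor of a maximal minor taken in general coordinates.

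The first lemma collects the known results that we need.

\begin{lem}\label{lem:known}
\begin{enumerate}
\item \textup{(\cite{LT,Ga})} We have $e(\fm;\Gamma_j)=m_j$ for $j<n$, and
\[
\ell(R[w]_k/M^k)=m_n\frac{k^{N-1}}{(N-1)!}+O(k^{N-2}).
\]
\item \textup{(Teissier's inequality, \cite{Te2,RS})} For $\fm$-primary ideals, $e(\fa\fb)^{1/n}\leq e(\fa)^{1/n}+e(\fb)^{1/n}$.
\item \textup{(\cite{LM,Cu})} If $\fa_k$ are $\fm$-primary ideals with $\fa_k\fa_l\subset\fa_{k+l}$, then $e(\fa_k)/k^n$ and $n!\,\ell(R/\fa_k)/k^n$ converge to the same limit.
\end{enumerate}
\end{lem}

The second lemma plays the role of Crofton's formula. It is a case of the theory of mixed Buchsbaum--Rim multiplicities \cite{KT}, and we recall the proof. For an $\fm$-primary ideal $\fb$, put
\[
P_\fb(t)=\nu_n+\sum_{j=0}^{n-1}\binom nj\frac{e(\fb;\Gamma_j)}{\binom{j+r-1}{j}}\,t^{n-j}.
\]

\begin{lem}\label{lem:slice}
For $t>0$ we have
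\[
\lim_{k\to\infty}\frac{n!\,(r-1)!}{k^{N-1}}\,\ell\big(R[w]_k/\fb^{\lfloor tk\rfloor}M^k\big)=P_\fb(t).
\]
\end{lem}

\begin{proof}
The conormal space $\operatorname{Proj}\bigoplus_kM^k\subset X\times\PP^{N-1}$ has dimension $N-1$. Blow up $\fb$ on it. Let $D$ be the exceptional divisor and $H$ the hyperplane class. For $i,k\gg0$, the length of $\fb^iM^k/\fb^{i+1}M^k$ is a polynomial with leading form $D\cdot(kH-iD)^{N-2}/(N-2)!$. For fixed $i$ it is $O(k^{N-2})$.

We have $D^{n+1}=0$, because $D$ is pulled back from the blow-up of $X$. Also, $j+r-1$ general hyperplanes cut out a variety that maps birationally onto $\Gamma_j$. So the leading form equals
\[
\sum_{j=0}^{n-1}e(\fb;\Gamma_j)\frac{k^{j+r-1}\,i^{n-1-j}}{(j+r-1)!\,(n-1-j)!}.
\]
Sum over $i<\lfloor tk\rfloor$ and add the length given by Lemma \ref{lem:known}(1).
\end{proof}

We now construct the convex function. Order the monomials in $w$ lexicographically, and write $|\alpha|=\sum\alpha_j$. For a submodule $V\subset R[w]_k$ and $|\alpha|=k$, let $\ini_\alpha V\subset R$ be the ideal of coefficients of $w^\alpha$ in those elements of $V$ that contain no larger monomial. Then
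\begin{equation}\label{eq:initial}
\ell(R[w]_k/V)=\sum_{|\alpha|=k}\ell(R/\ini_\alpha V),\qquad
\ini_\alpha V\cdot\ini_\beta V'\subset\ini_{\alpha+\beta}(VV').
\end{equation}
For $x=(\alpha,l)\in\N^{r+1}$, put $\fa_x=\ini_\alpha(\fb^lM^{|\alpha|})$. Let $\sigma$ be the uniform probability measure on the simplex $\Sigma=\{\alpha\in\R^r_{\geq0}:|\alpha|=1\}$.

\begin{lem}\label{lem:psi}
There is a continuous convex function $\psi\geq0$ on $\R^{r+1}_{\geq0}$, homogeneous of degree one, with the following properties.
\begin{enumerate}
\item Suppose that $x_k\in\N^{r+1}$, that $x_k/k\to x$, and that $x_k$ vanishes in each coordinate in which $x$ does. Then $e(\fa_{x_k})/k^n$ and $n!\,\ell(R/\fa_{x_k})/k^n$ both tend to $\psi(x)^n$.
\item For all $t\geq0$ we have $\int_\Sigma\psi(\alpha,t)^n\,d\sigma(\alpha)=P_\fb(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:initial} we have $\fa_x\fa_y\subset\fa_{x+y}$. Since $M$ and $\fb$ have finite colength, $\fm^{c|x|}\subset\fa_x$ for some constant $c$. Moreover $\fa_x$ decreases in each coordinate. This is clear for $l$. For $\alpha_j$ it holds because $\partial/\partial w_j$ maps $\fb^lM^{k+1}$ into $\fb^lM^k$.

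For $x\in\N^{r+1}$, define $\psi(x)=\lim e(\fa_{kx})^{1/n}/k$, with $\psi(0)=0$. This function is homogeneous and nondecreasing, and by Teissier's inequality it is subadditive. It is therefore Lipschitz, and extends to a convex homogeneous function on $\R^{r+1}_{\geq0}$.

Assertion (1) holds along rational rays by Lemma \ref{lem:known}(3). The general case follows from monotonicity, by squeezing $x_k$ between points on two nearby rational rays. For $t>0$, assertion (2) follows from Lemma \ref{lem:slice}, \eqref{eq:initial}, assertion (1) and bounded convergence. The case $t=0$ follows by continuity.
\end{proof}

We prove Theorem \ref{thm:teissier} together with two inequalities that will be used in \S\ref{sec:low}.

\begin{thm}\label{thm:convex}
The sequence $\nu_0,\dots,\nu_n$ is log-convex and nondecreasing. Moreover
\begin{equation}\label{eq:J}
e(J)\leq r^n\nu_n,\qquad e(J;\Gamma_{n-1})\leq r\binom{N-2}{n-1}\nu_n .
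\end{equation}
\end{thm}

\begin{proof}
By Lemma \ref{lem:psi}, the function $u=P_\fb^{1/n}$ is the $L^n(\sigma)$-norm of a family of nonnegative convex functions of $t$. Hence $u$ is convex on $[0,\infty)$.

First take $\fb=\fm$, so that $P_\fm(t)=\sum_j\binom nj\nu_jt^{n-j}$. The inequality $u''(0)\geq0$ reads $\nu_{n-1}^2\leq\nu_{n-2}\nu_n$. Applying it to $X_2,\dots,X_n$ gives log-convexity. Since $\Gamma_1$ is cut out by an element of $\fm^r$, we have $m_1\geq rm_0$. Thus $\nu_1\geq\nu_0$, and the sequence is nondecreasing.

Next take $\fb=J$ and put $a=e(J)^{1/n}$. As $t\to\infty$,
\[
u(t)=at+\frac{e(J;\Gamma_1)}{ra^{n-1}}+o(1).
\]
By convexity, $u(t)-at$ is nonincreasing. Since $\Gamma_1$ is cut out by an element of $J$, we have $e(J;\Gamma_1)\geq e(J)$. Therefore $\nu_n^{1/n}=u(0)\geq a/r$, which is the first inequality in \eqref{eq:J}. The second is the inequality $u'(0)\leq a\leq r\nu_n^{1/n}$.
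\end{proof}

\section{An asymptotically sharp estimate of the geometric genus}\label{sec:estimate}

The dualizing module of $X$ is generated by the residue $\omega_0$ of $dz_1\wedge\dots\wedge dz_N/(f_1\cdots f_r)$. If $\rho:Y\to X$ is a resolution, then $\rho_*\omega_Y=I\omega_0$ for an ideal $I\subset R$, and $p_g=\ell(R/I)$.

\begin{thm}[= Theorem \ref{thm:estimate}]\label{thm:estimate2}
We have
\[
n!\,p_g\leq\nu_n\int_{[0,1]^r}|\alpha|^n\,d\alpha .
\]
\end{thm}

We need two lemmas. The first compares the cube with the simplex.

\begin{lem}\label{lem:cube}
Let $\varphi$ be a continuous convex function on $\R^r_{\geq0}$, homogeneous of degree $n$. Then
\[
\int_{[0,1]^r}\varphi\,d\alpha\leq\int_{[0,1]^r}|\alpha|^n\,d\alpha\cdot\int_\Sigma\varphi\,d\sigma .
\]
\end{lem}

\begin{proof}
We may assume $r\geq2$. Fix $0<s<r$ and let $Q=s\Sigma\cap[0,1]^r$. It suffices to show that the mean of $\varphi$ over $Q$ is at most its mean over $s\Sigma$.

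For $i<j$, let $A_{ij}$ be the operator that averages a function over the segments of $s\Sigma$ on which only $\alpha_i$ and $\alpha_j$ vary:
\[
A_{ij}\varphi(\alpha)=\int_0^1\varphi\big(\dots,v(\alpha_i+\alpha_j),\dots,(1-v)(\alpha_i+\alpha_j),\dots\big)\,dv .
\]
It preserves convexity. If such a segment meets $Q$, it does so in a concentric subsegment. The mean of a convex function over a concentric subsegment is at most its mean over the whole segment. Hence $\int_Q\varphi\leq\int_QA_{ij}\varphi$. If $A$ is the average of the $A_{ij}$, iteration gives $\int_Q\varphi\leq\int_QA^k\varphi$ for all $k$.

The $A_{ij}$ are orthogonal projections of $L^2(s\Sigma)$. By the spectral theorem, $A^k\varphi$ converges in $L^2$ to the projection of $\varphi$ onto their common fixed space. A function in this space is constant in every edge direction, hence constant. So $A^k\varphi$ tends to the mean of $\varphi$ over $s\Sigma$, and the lemma follows.
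\end{proof}

The second lemma takes place in characteristic $p$. By a \emph{general reduction} we mean the following. We spread out $X$, $\rho$ and any given finite set of further data over a finitely generated subring of $\C$, and specialize at a general closed point. The residue field is finite, and its characteristic $p$ can be taken arbitrarily large. The given inclusions and finite lengths are preserved, as is the equality $\rho_*\omega_Y=I\omega_0$. We keep the same letters for the reduced objects.

\begin{lem}\label{lem:frobenius}
In a general reduction of characteristic $p$, we have
\[
p^Np_g\leq\sum_{\alpha\in\{0,\dots,p-1\}^r}\ell\big(R\big/I\cdot\ini_\alpha M^{|\alpha|}\big).
\]
\end{lem}

\begin{proof}
Let $\tilde I\subset\cO$ be the preimage of $I$, and let $\tilde I^{[p]}$ be the ideal generated by the $p$-th powers of its elements. Since Frobenius is flat on $\cO$, we have $\ell(\cO/\tilde I^{[p]})=p^Np_g$. We first recall that
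\begin{equation}\label{eq:fedder}
(f_1\cdots f_r)^{p-1}\,\tilde I\subset\tilde I^{[p]} .
\end{equation}
Each $g\in\cO$ is uniquely a sum $\sum g_\beta^pz^\beta$ with $0\leq\beta_i<p$. Put $\Theta(g)=g_{(p-1,\dots,p-1)}$. The Cartier operator on $\omega_X$ sends $g\omega_0$ to $\Theta((f_1\cdots f_r)^{p-1}g)\,\omega_0$ (see \cite{Fe}). It preserves $\rho_*\omega_Y$, because it preserves regular top forms on $Y$ (cf.\ \cite{Sm}). Apply this to $z^\beta g$ for $g\in\tilde I$ and all $\beta$. We find that all coefficients in the expansion of $(f_1\cdots f_r)^{p-1}g$ lie in $\tilde I$, which is \eqref{eq:fedder}.

Now filter $\cO$ by the powers of $(f_1,\dots,f_r)$. The graded ring is $R[t_1,\dots,t_r]$, where $t_j$ is the class of $f_j$. The ideal $\mathcal I\subset R[t]$ of initial forms of $\tilde I^{[p]}$ has colength $p^Np_g$. It contains each $t_j^p$, and by \eqref{eq:fedder} it contains $I\,(t_1\cdots t_r)^{p-1}$.

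The derivation $\partial/\partial z_i$ preserves $\tilde I^{[p]}$ and lowers the filtration by at most one. On $R[t]$ it induces the $R$-linear operator
\[
\sum_{j=1}^r\frac{\partial f_j}{\partial z_i}\,\frac{\partial}{\partial t_j},
\]
which therefore preserves $\mathcal I$. If we let $w_j$ act as $\partial/\partial t_j$, this operator is $\partial F/\partial z_i$. Consider the map
\[
R[w]\longrightarrow R[t]/\mathcal I,\qquad G\longmapsto G(\partial/\partial t)\,(t_1\cdots t_r)^{p-1}.
\]
It is surjective, since $(p-1)!\neq0$. Its kernel contains $IM^k$ for every $k$, and it contains every monomial $w^\alpha$ with some $\alpha_j\geq p$. The lemma now follows from \eqref{eq:initial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate2}]
Write $\fa_\gamma=\ini_\gamma M^{|\gamma|}$ for the ideals defined over $\C$. Choose $c\geq1$ with $\fm^c\subset I$ and $\fm^cR[w]_1\subset M$.

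\smallskip
\emph{Step 1. For every integer $L\geq1$,}
\begin{equation}\label{eq:L}
n!\,p_g\leq L^{-N}\sum_{\gamma\in\{0,\dots,L-1\}^r}e(\fa_\gamma\fm^{cr}).
\end{equation}
For each of these finitely many $\gamma$, take a minimal reduction $\fq_\gamma$ of $\fa_\gamma\fm^{cr}$. It is a parameter ideal, and $\ell(R/\fq_\gamma)=e(\fa_\gamma\fm^{cr})$. Pass to a general reduction. We include among the data the ideals $\fq_\gamma$, and elements of $M^{|\gamma|}$ whose leading coefficients generate $\fa_\gamma$.

Put $b=\lceil p/L\rceil$. Each $\alpha\in\{0,\dots,p-1\}^r$ can be written as $b\gamma+\beta$ with $0\leq\gamma_j<L$ and $0\leq\beta_j<b$. Then
\[
I\cdot\ini_\alpha M^{|\alpha|}\supset\fm^c\,\fa_\gamma^b\,\fm^{c|\beta|}\supset\fq_\gamma^b .
\]
The reduced ring is still Cohen--Macaulay, so $\ell(R/\fq_\gamma^b)=\binom{b+n-1}{n}\ell(R/\fq_\gamma)$. Lemma \ref{lem:frobenius} gives
\[
p^Np_g\leq b^r\binom{b+n-1}{n}\sum_\gamma e(\fa_\gamma\fm^{cr}).
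\]
Letting $p\to\infty$ proves \eqref{eq:L}.

\smallskip
\emph{Step 2. Let $L\to\infty$.}
By Teissier's inequality, $e(\fa_\gamma\fm^{cr})^{1/n}\leq e(\fa_\gamma)^{1/n}+O(1)$. So \eqref{eq:L}, Lemma \ref{lem:psi}(1) and bounded convergence give
\[
n!\,p_g\leq\int_{[0,1]^r}\psi(\alpha,0)^n\,d\alpha .
\]
The integrand is convex and homogeneous of degree $n$. Its mean over $\Sigma$ is $\nu_n$, by Lemma \ref{lem:psi}(2). Lemma \ref{lem:cube} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n\geq4$]
If $r=1$, then $\mu_{n-1}\leq\mu$ by \cite{Te1}. Hence $(n+1)!\,p_g\leq2\mu$, which suffices.

Assume $r\geq2$. Put $[r]_j=r(r+1)\cdots(r+j-1)$ and $s_n=\int_{[0,1]^r}(2|\alpha|)^n\,d\alpha$. By Theorem \ref{thm:estimate2}, it is enough to show that $n!\,\mu>s_n\nu_n$. We have $\mu_j=m_j-m_{j-1}+\mu_{j-2}$ and $j!\,m_j=[r]_j\nu_j$. Together with Theorem \ref{thm:convex}, this gives
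\begin{equation}\label{eq:mu}
j!\,\mu_j=[r-1]_j\,\nu_j+j[r]_{j-1}(\nu_j-\nu_{j-1})+j!\,\mu_{j-2}>[r-1]_j\,\nu_j .
\end{equation}
A direct computation gives
\[
s_4=r^4+2r^3+\tfrac13r^2-\tfrac2{15}r,\qquad s_5=r^5+\tfrac{10}3r^4+\tfrac53r^3-\tfrac23r^2 .
\]

Let $n\geq5$. We have $[r-1]_5-s_5=\frac r3(5r^3+10r^2-13r-18)>0$. For $k\geq1$, integration by parts shows that
\[
s_{k+1}-rs_k=2k\int_{[0,1]^r}(2|\alpha|)^{k-1}\sum_i\alpha_i(1-\alpha_i)\,d\alpha ,
\]
and the right side lies between $0$ and $krs_{k-1}/2$. Hence $s_{k+1}\leq(r+k/2)s_k$ for $k\geq2$. By induction $s_n\leq[r-1]_n$ for all $n\geq5$, and \eqref{eq:mu} concludes this case.

Let $n=4$. A log-convex sequence is convex, so $\nu_4-\nu_3\geq\frac12(\nu_4-\nu_2)$. Also $2[r]_3\geq12r(r-1)$, and $24\mu_2>12r(r-1)\nu_2$ by \eqref{eq:mu}. Inserting these in \eqref{eq:mu} with $j=4$, we get
\[
24\mu>\big([r-1]_4+12r(r-1)\big)\nu_4 .
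\]
Finally, $s_4-[r-1]_4=\frac43r^2+\frac{28}{15}r\leq12r(r-1)$ for $r\geq2$.
\end{proof}

The following example, due to Kerner and N\'emethi, shows that our constants cannot be improved.

\begin{example}\label{ex}
Let $f_1,\dots,f_r$ be general forms of degree $d$. Then $\nu_j=d^r(d-1)^j$ and, by \cite{KN2},
\[
p_g=\sum_{k\in\N^r,\ |k|=n}\ \prod_{i=1}^r\binom d{k_i+1}.
\]
For fixed $r$ and $d\to\infty$, both $\mu/p_g$ and $m_n/p_g$ tend to $C_{n,r}$. So the constant in Theorem \ref{thm:estimate} is optimal. For $d=2$ and $r\to\infty$, we have $p_g=2^{r-n}\binom rn$ and $\mu\sim2^rr^n/n!$. So $\mu/p_g\to2^n$, and the constant in Theorem \ref{thm:main} is optimal.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:asymptotic}]
Put $\theta=\nu_n/\nu_{n-1}$. Then $\mu_{n-1}<m_{n-1}=\frac{n}{(N-1)\theta}m_n$. By Theorem \ref{thm:estimate} and Example \ref{ex}, it suffices to show that a bound $\theta\leq B$ implies a bound on $\mu$.

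By log-convexity, such a bound gives $\nu_n\leq B^nm_0$ and $m_1\leq rBm_0$. Let $\delta$ be the delta invariant of the curve $X_1\subset\C^{r+1}$. This curve has at most $m_0$ branches, so Milnor's formula gives $m_1\geq2\delta$. Comparing the colengths of $\fm^k$ on $X_1$ and on its normalization, we get $\delta\geq km_0-\binom{k+r}{r+1}$ for all $k$. Taking $k>rB$ bounds $m_0$, and hence $\nu_n$ and $\mu$.
\end{proof}

\section{Surfaces and threefolds}\label{sec:low}

In this section we prove Theorem \ref{thm:low}. It implies the remaining cases of Theorem \ref{thm:main}, since together with Theorem \ref{thm:teissier} it gives
\begin{align*}
3\mu-12p_g&\geq r(\nu_2-\nu_1)+2\mu_0>0&&\text{if }n=2,\\
3\mu-24p_g&\geq r(r+1)(\nu_3-\nu_2)+3\mu_1>0&&\text{if }n=3.
\end{align*}
We will use that $dz_{i_1}\wedge\dots\wedge dz_{i_n}=\pm\Delta\,\omega_0$ on $X$, where $\Delta$ is the Jacobian minor in the complementary variables.

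\begin{proof}[Proof of Theorem \ref{thm:low} for $n=2$]
Let $E$ be the exceptional set of the minimal resolution, and let $K$ be the divisor of $\omega_0$ on this resolution. Laufer's formula \cite{La,Wa} states that
\begin{equation}\label{eq:laufer}
12p_g=\mu-K^2+b_1(E)-b_2(E).
\end{equation}
Here $b_2(E)\geq1$, and $b_1(E)$ is the first Betti number of the link. A general linear form defines an open book on the link whose page is the Milnor fibre of $X_1$ \cite{Ha}. The first homology of the page surjects onto that of the link, so $b_1(E)\leq\mu_1$.

To bound $-K^2$, take a resolution $Y$ on which $J\cO_Y=\cO_Y(-Z)$ and $\fm\cO_Y=\cO_Y(-W)$. Let $\kappa$ be the pull-back of $-K$. On exceptional divisors we use the positive definite form $\langle A,B\rangle=-A\cdot B$. Then
\[
\langle Z,Z\rangle=e(J),\qquad\langle W,W\rangle=m_0,\qquad\langle Z,W\rangle=e(J;X_1).
\]
A minor $\Delta$ taken in general coordinates has the same order as $J$ on each branch of $X_1$. Hence $e(J;X_1)=\ell(\cO_{X_1}/\Delta)\geq e(\fm;\Gamma_1)=m_1$.

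Let $C$ be a component of $E$, and denote coefficients along $C$ by a subscript. Every form $dz_i\wedge dz_j$ vanishes along $C$ to order at least $2W_C-1\geq W_C$. Thus $Z_C-\kappa_C\geq W_C$. Now $K$ is nef, and $\kappa$ is orthogonal to the exceptional curves of $Y$ that do not appear in $E$. It follows that $\langle\kappa,\kappa\rangle\leq\langle Z-W,\kappa\rangle$. By the Cauchy--Schwarz inequality and \eqref{eq:J},
\[
-K^2\leq\langle Z-W,Z-W\rangle\leq\frac{2r}{r+1}m_2-2m_1+m_0 .
\]
Substituting these bounds in \eqref{eq:laufer} proves the assertion.
\end{proof}

For threefolds we fibre $X$ by curves and use Frobenius on the base only. We need the following form of Mumford's computation \cite{Mu}.

\begin{lem}\label{lem:grr}
Let $g:\cC\to T$ be a flat projective family of reduced connected local complete intersection curves over a smooth projective surface, with smooth general fibre. Let $\Crit(g)$ be its critical scheme. Then
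\[
\ch_2(g_*\omega_{\cC/T})=\tfrac1{24}\,c_1(\omega_{\cC/T})\cdot[\Crit(g)].
\]
\end{lem}

\begin{proof}
The sheaf $\Omega=\Omega_{\cC/T}$ has a two-term locally free resolution, whose degeneracy scheme is $\Crit(g)$. This scheme is finite over a proper closed subset of $T$, so it has the expected codimension two. Since $\cC$ is Cohen--Macaulay, Porteous' formula gives $c_2(\Omega)\cap[\cC]=[\Crit(g)]$. Also $c_1(\Omega)=c_1(\omega_{\cC/T})$ and $R^1g_*\omega_{\cC/T}=\cO_T$. The degree three part of $\ch(\omega_{\cC/T})\operatorname{td}(\Omega^\vee)$ is $c_1(\Omega)c_2(\Omega)/24$. Now apply the Riemann--Roch theorem for local complete intersection morphisms \cite[\S18.3]{Fu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low} for $n=3$]
We argue in four steps.

\smallskip
\emph{Step 1. A family of curves.}
Adding general terms of high order to the $f_j$ does not change the germ. So we may assume that the $f_j$ define a complete intersection $\bar X\subset\PP^N$ of large multidegree, which is smooth away from $0$ and transverse to the hyperplane at infinity.

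Let $z_1,z_2$ be general linear forms. The centre of the projection $(z_1,z_2)$ meets $\bar X$ transversally in finitely many points. Blowing them up, we get a flat morphism $\pi:\cX\to S=\PP^2$. Its fibres are complete intersection curves with ample dualizing sheaf. They are reduced, since each of their components meets the centre. By Bertini's theorem, the fibre over $s=\pi(0)$ is singular only at $0$. Near $0$, the critical locus of $\pi$ is the polar curve $\Gamma=\Gamma_2$, and $\omega_{\cX/S}$ is generated by $\eta=\omega_0/(dz_1\wedge dz_2)$.

\smallskip
\emph{Step 2. The fibres have nodes along $\Gamma\setminus\{0\}$, and the function $h=\operatorname{Res}(\eta)^{-2}$ on $\Gamma\setminus\{0\}$ satisfies}
\begin{equation}\label{eq:h}
\ord_\Gamma h\leq2e(J;\Gamma)-2m_2 .
\end{equation}
Here $\operatorname{Res}$ is the residue at the node, which is defined up to sign, and $\ord_\Gamma$ is the sum of the orders on the branches of $\Gamma$ at $0$.

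Fix a branch. The limits at $0$ of tangent spaces of $X$ form a family of dimension at most two, so the general form $dz_1$ vanishes on none of them. Choose linear coordinates $z_3,z_4$ such that $dz_1,dz_3,dz_4$ are independent on the limit tangent space along the branch. Then $\omega_0=\pm\,dz_1\wedge dz_3\wedge dz_4/\Delta$, where $\ord\Delta=\ord J$ on the branch. Near a point of the punctured branch, write $z_2=\phi(z_1,z_3,z_4)$ on $X$, and denote derivatives of $\phi$ by subscripts.

As the projection varies, the polar curves form an algebraic family. By normalizing its total space we see that, near a general projection, the branches can be parametrized simultaneously, with constant orders of $\fm$ and of $z_1$. We apply this to the projections $(z_1,\,z_2-u_3z_3-u_4z_4)$. Our branch then moves in a holomorphic family $z(t,u)$ in which every coordinate is divisible by $t^{\ord\fm}$. After reparametrizing, $z_1(t,u)$ is a fixed power of $t$.

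The equations of these polar curves are $\phi_i(z(t,u))=u_i$ for $i=3,4$. Differentiating in $u$ gives
\[
\det(\phi_{ij})_{i,j=3,4}\cdot\det\Big(\frac{\partial z_i}{\partial u_j}\Big)_{i,j=3,4}=1 .
\]
So the Hessian $\det(\phi_{ij})$ is nonzero on the punctured branch. There the fibres are nodal and the critical scheme is reduced. Moreover $\ord\det(\phi_{ij})\leq-2\ord\fm$. Since $\eta=\pm\Delta^{-1}dz_3\wedge dz_4/d\phi$ on the fibre, we have $h=-\Delta^2\det(\phi_{ij})$. Summing over the branches proves \eqref{eq:h}.

\smallskip
\emph{Step 3. Comparison of two Hodge bundles.}
By Step 2, the fibres of $\pi$ are stable over a punctured neighbourhood of $s$. We apply stable reduction \cite[2.24]{dJ} over $s$ and leave the family unchanged elsewhere. This gives a smooth projective surface $T$, a generically finite morphism $\tau:T\to S$ of some degree $d$, and a flat projective family $g:\cC\to T$. The family $\cC$ has stable fibres over $D=\tau^{-1}(s)$ and coincides with $\cX_T=\cX\times_ST$ outside $D$.

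Put $\mathcal E_0=\pi_*\omega_{\cX/S}$ and $\mathcal E=g_*\omega_{\cC/T}$. We claim that
\begin{equation}\label{eq:ch}
\ch_2(\tau^*\mathcal E_0)-\ch_2(\mathcal E)=\frac d{48}\ord_\Gamma h .
\end{equation}
Apply Lemma \ref{lem:grr} to $\cX_T$ and to $\cC$. The critical curves lying over $D$ contribute nothing. Indeed, in $\cX_T$ they map to the point $0\in\cX$, and in $\cC$ the squared residue trivializes $\omega_{\cC/T}^{\otimes2}$ along them.

The other critical curves of the two families correspond to each other, with the same multiplicities. On their normalizations, the squares of the two dualizing sheaves agree away from $D$. At points over $D$ they are generated by $\eta^2$ and $h\eta^2$ respectively. So the difference of their degrees is the total order of $h$ at these points, counted with the multiplicities of the curves. By the projection formula this total is $d\ord_\Gamma h$, which proves \eqref{eq:ch}.

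\smallskip
\emph{Step 4. We have $d\,p_g\leq\ch_2(\tau^*\mathcal E_0)-\ch_2(\mathcal E)$.}

Let $\rho:Y\to\cX$ be a resolution, and put
\[
\mathcal J=(\pi\rho)_*\omega_Y\subset\pi_*\omega_\cX=\omega_S\otimes\mathcal E_0 .
\]
We have $R^i\rho_*\omega_Y=0$ for $i>0$ by Grauert--Riemenschneider vanishing, and $R^1(\pi\rho)_*\omega_Y$ is torsion free by \cite{Ko}. So $R^1\pi_*(\rho_*\omega_Y)\to R^1\pi_*\omega_\cX$ is injective. The long exact sequence then shows that $\mathcal J$ has colength $p_g$.

Near $g^{-1}(D)$, the singularities of $\cC$ have the form $uv=t$ with $t$ a nonzero function on $T$, so they are canonical. Hence, over a neighbourhood of $s$, sections of $\omega_T\otimes\mathcal E=g_*\omega_\cC$ are regular $3$-forms on a resolution of $\cC$. Their traces are regular on $Y$. The trace therefore defines a map
\begin{equation}\label{eq:trace}
\tau_*(\omega_T\otimes\mathcal E)\longrightarrow\mathcal J ,
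\end{equation}
which away from $s$ is induced by the usual trace $\tau_*\omega_T\to\omega_S$.

Pass to one general reduction of these data. Let $q$ be a power of the cardinality of the residue field, let $\Phi$ be the $q$-th power Frobenius of $T$, and put $\lambda=\tau\circ\Phi$. The algebra $\mathcal A=\lambda_*\cO_T$ is normal and finite over the smooth surface $S$, so it is locally free, of rank $dq^2$. The Frobenius trace followed by \eqref{eq:trace} maps the $\mathcal A$-module $\lambda_*(\omega_T\otimes\Phi^*\mathcal E)$ to $\mathcal J$. By adjunction we get a map
\[
\lambda_*(\omega_T\otimes\Phi^*\mathcal E)\longrightarrow\mathcal A^\vee\otimes\mathcal J .
\]
By duality for finite morphisms, it is an isomorphism outside a finite set. It is injective, because its source is torsion free. Since $R^1\lambda_*$ has finite length and $R^2\lambda_*=0$, we obtain
\begin{align*}
\chi(T,\omega_T\otimes\Phi^*\mathcal E)
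&\leq\chi(S,\mathcal A^\vee\otimes\omega_S\otimes\mathcal E_0)-dq^2p_g\\
&=\chi(S,\mathcal A\otimes\mathcal E_0^\vee)-dq^2p_g\\
&=\chi(T,\Phi^*\tau^*\mathcal E_0^\vee)+\operatorname{rk}\mathcal E_0\cdot\ell(R^1\tau_*\cO_T)-dq^2p_g .
\end{align*}
By Riemann--Roch on $T$, the left side is $q^2\ch_2(\mathcal E)+O(q)$, and the first term of the last line is $q^2\ch_2(\tau^*\mathcal E_0)+O(q)$. Letting $q\to\infty$ completes Step 4.

\smallskip
Finally, Step 4, \eqref{eq:ch}, \eqref{eq:h} and \eqref{eq:J} give
\[
24p_g\leq e(J;\Gamma_2)-m_2\leq r\binom{r+1}2\nu_3-m_2=\frac{3r}{r+2}m_3-m_2 .\qedhere
\]
\end{proof}

\section{Relations to known results}\label{sec:relations}

For surfaces, Koll\'ar and N\'emethi \cite{KoN} proved Durfee's conjecture on the sign of the signature for hypersurfaces and for strict complete intersections of large multiplicity. They also proved a strong Durfee type inequality when the resolution lattice is unimodular. The closest earlier result to ours is due to Enokizono \cite{En}, who uses fibred surfaces. In the notation of \eqref{eq:laufer}, it reads
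\[
C_{2,r}\,p_g\leq\mu+b_1(E)-b_2(E).
\]
This gives $\mu>4p_g$ when $b_1(E)\leq b_2(E)$. Since $b_1(E)\leq\mu_1$, it also contains the case $n=2$ of Theorem \ref{thm:estimate}. The term $-2m_1$ in Theorem \ref{thm:low} is what allows us to drop every assumption on the link.

For $n\geq3$, the exact inequality (b) was proved by Yau and Zhang \cite{YZ} for weighted homogeneous hypersurfaces. Kerner and N\'emethi proved it for homogeneous complete intersections \cite{KN2} and for non-degenerate ones with large Newton diagrams \cite{KN3}. These proofs start from combinatorial formulas for $\mu$ and $p_g$. On those classes they are more precise than Theorem \ref{thm:estimate}, which on the other hand applies to every isolated complete intersection singularity.

For $r=1$, Theorem \ref{thm:teissier} is the log-convexity of the mixed multiplicities of $J$ and $\fm$ \cite{Te2,RS}. This is the algebraic form of the inequality for higher Lelong numbers used in \cite{DLLWZ}. Inequalities of Teissier type for modules were studied by Kleiman and Thorup \cite{KT}, and the use of leading coefficients to obtain convexity comes from the theory of Okounkov bodies \cite{LM}. The normalization by $\binom{j+r-1}j$ is essential for our purpose. With it, the log-convexity inequalities are equalities in Example \ref{ex}.

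\end{document}
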